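\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\J}{\mathcal J}
\newcommand{\ov}{\overline}
\renewcommand{\phi}{\varphi}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Typical holes for hyperbolic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

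\begin{document}

\begin{abstract}
Let $\La$ be a hyperbolic basic set or a repeller of a $C^{1+\al}$ map in any
dimension, and let $\J_t$ be the set of points of $\La$ whose orbits avoid the
hole $\{f>t\}$. We prove that for all $C^{1+\al}$ functions $f$ outside a set of
codimension one,
\begin{enumerate}
\item the entropy of $\J_t$ is continuous in $t$;
\item the first orbit to survive is a single cycle, and it stays alone for an
interval of values of $t$;
\item positive entropy is reached either through an infinite cascade of cycles,
or when an orbit asymptotic to an earlier cycle leaves the hole.
\end{enumerate}
In particular, a typical family contains no supercritical holes apart from
degenerate ones. Claim (2) answers a question of Yoccoz in every dimension; for
surface horseshoes it was answered by Moreira.
\end{abstract}

\maketitle

\section{Introduction and initial results}

This paper is about the way in which a map with a hole becomes chaotic as the
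hole shrinks. Let $S$ be a map of a compact set $\La$ onto itself. A {\em hole}
is an open set $H\subset\La$, which we do not require to be connected. Its
{\em survivor set} $\J(H)$ consists of the points whose orbits avoid $H$; orbits
are two-sided if $S$ is invertible.

For the doubling map two different scenarios are well known. The symmetrical
holes $(a,1-a)$ release cycles of periods $2,4,8,\dots$ one by one, and positive
entropy comes only at the end of this cascade. On the other hand, Sidorov
\cite{Si} found holes at which everything happens at once.

\begin{Def}[\cite{Si}]
A hole $H_0$ is {\em supercritical} if $\J(H)$ contains nothing but fixed points
whenever $\ov{H_0}\subset H$, whereas $\dim_H\J(H)>0$ whenever
$\ov H\subset H_0$.
\end{Def}

He listed all supercritical intervals for the doubling map. There is a
degenerate family, namely $(a,1/2)$ with $a\le1/4$ and its mirror image, where
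one endpoint is a preimage of the fixed point. The others are described by
Sturmian words and their limits. The one-dimensional theory was continued in
\cite{GS,Cl}, and convex holes for the baker's map were studied in \cite{CHS}.
These papers rely on the lexicographic order of expansions, which has no
counterpart for a general hyperbolic map.

Our goal is to find out which scenarios are typical, for any hyperbolic map in
any dimension. We take a function $f$ and consider the shrinking holes
\[
H_t=\{x\in\La: f(x)>t\},\qquad \J_t=\J(H_t).
\]
The least $t$ with $\J_t\ne\varnothing$ is also known as the minimum of the
dynamical Markov and Lagrange spectra of $f$. In 1998 Yoccoz asked whether this
minimum is typically given by a periodic orbit. Moreira \cite{Mo} proved that it
is, and that it is isolated, for an open and dense set of $f$ when $\La$ is a
horseshoe of a $C^2$ surface diffeomorphism. His proof starts from the
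continuity of the dimensions of $\J_t$ for such horseshoes, due to Cerqueira,
Matheus and Moreira \cite{CMM}; for expanding circle maps continuity goes back
to Urba\'nski \cite{Ur}. Both \cite{CMM} and \cite{Mo} use that $f$ is monotone
along one-dimensional stable and unstable leaves. For other results on large
holes in hyperbolic systems see \cite{BKT,DW}, and for the related problem of
optimizing the average of $f$ along an orbit see \cite{Co}.

Our main result is Theorem~\ref{thm:main}, which establishes the three claims of
the abstract. It covers Anosov diffeomorphisms, hyperbolic attractors,
horseshoes and expanding maps, with no assumption on dimension or conformality.
The codimension of the exceptional set is sharp, and it is Sidorov's Sturmian
holes that show this (Example~\ref{ex:sharp}).

Let us fix the set-up. Let $M\subset\BR^d$ be a compact smooth manifold,
$0<\al\le1$, and let $S:M\to M$ be of class $C^{1+\al}$. Let $\La=S\La$ be an
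infinite, compact, transitive and locally maximal set. We assume that either
$S$ is a diffeomorphism and $\La$ is hyperbolic (the {\em invertible case}), or
$DS$ is uniformly expanding on $\La$ (the {\em expanding case}). In the
expanding case we put $E^s=0$ and use only nonnegative powers of $S$. A
{\em full orbit} is a sequence $(x_j)_{j\in\BZ}$ in $\La$ with $Sx_j=x_{j+1}$,
and a {\em cycle} is a periodic orbit. Distances are Euclidean, and $B(x,r)$ is
the closed ball in $\La$.

We need the following standard facts; see \cite[\S6.4 and Chapter~18]{KH},
\cite{Bo} and \cite[Chapter~7]{Ru}. They hold with suitable constants
$0<\la<1$, $L\ge\max\{e,1/\la\}$ and $C,\rho_0>0$.

\smallskip\noindent{\em Hyperbolicity.} There is a continuous invariant
splitting $T_\La M=E^s\oplus E^u$ with $|DS^jv|\le C\la^j|v|$ on $E^s$ and
$|DS^jv|\ge C^{-1}\la^{-j}|v|$ on $E^u$, for $j\ge0$. The map $S^j$ is
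$L^{|j|}$-Lipschitz and has $C^{1+\al}$ norm $O(L^{|j|})$.

\smallskip\noindent{\em Expansiveness.} Two full orbits which stay within
$\rho_0$ of each other coincide.

\smallskip\noindent{\em Shadowing.} If $z\in\La$ and
$|S^nz-z|\le\de\le\rho_0$, then there is $p\in\La$ with $S^np=p$ and
\begin{equation}\label{eq:closing}
|S^jp-S^jz|\le C\de\la^{\min\{j,n-j\}},\qquad 0\le j\le n.
\end{equation}
We say that $p$ {\em closes} the segment $z,\dots,S^nz$. Also, if a nonperiodic
full orbit tends to the same cycle in both directions, then every neighbourhood
of its closure contains a compact invariant subset of $\La$ of positive entropy.

\smallskip\noindent{\em Coding.} There are an irreducible two-sided topological
Markov chain $(\Si,\si)$ on a finite alphabet $\mathcal A$ and a surjection
$\pi:\Si\to\La$ with $\pi\si=S\pi$. If $\om$ and $\om'$ agree on $[-n,n]$,
$n\ge0$, then $|\pi\om-\pi\om'|\le\min\{C\la^n,\rho_0/3\}$. In the invertible
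case $\pi$ is bounded-to-one. In the expanding case it is a bounded-to-one
function of $(\om_j)_{j\ge0}$. In either case $\pi$ preserves the topological
entropy $h(X)$ of every subshift $X\subset\Si$.

\smallskip
Counting cylinders, we obtain for the upper box dimension
\begin{equation}\label{eq:box}
\ov{\dim}_B\,\pi X\le 2h(X)/\log(1/\la).
\end{equation}
We write $F=f\circ\pi$. The functions to which our results apply are the
following.

\begin{Def}\label{def:regular}
A function $f\in C^{1+\al}(M)$ is {\em regular} if it has two properties.
\begin{enumerate}
\item[(R1)] There are $m$ and $A$ such that, for all large $n$, no $m$ distinct
sequences in $\Si$ which agree outside $[0,n)$ have their values of $F$ in an
interval of length $e^{-An}$.
\item[(R2)] For every subshift $X\subset\Si$ with $h(X)=0$ and every $\e>0$
there is $c>0$ such that $|f(z)-f(z')|\ge c|z-z'|^{1+\e}$ for all
$z,z'\in\pi X$.
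\end{enumerate}
\end{Def}

An inequality like (R2) is used in \cite[Proposition~1]{Mo}, and it is a version
of the embedding theorem of Hunt and Kaloshin \cite{HK}. Property (R1) is what
will replace monotonicity along the leaves. Our first result says that almost
all functions are regular. It needs a quantitative form of the familiar fact
that a finite-to-one coding has no ``diamonds''.

\begin{lemma}\label{lem:sep}
If $\om\ne\om'$ agree outside $[0,n)$, then $|\pi\om-\pi\om'|\ge\rho_0L^{-n}/3$.
\end{lemma}

\begin{proof}
Otherwise $|\pi\si^j\om-\pi\si^j\om'|<\rho_0/3$ for $0\le j<n$. Let $w,w'$ be
the restrictions of $\om,\om'$ to $[-1,n]$, and choose $v$ such that $wvw$ is
admissible. Consider all bi-infinite concatenations of $wv$ and $w'v$ in which a
block starts at $0$. The orbits coded by any two of them stay within $\rho_0$ of
each other, and so coincide. These sequences have uncountably many different
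right halves, which contradicts the finiteness of the fibres of $\pi$.
\end{proof}

\begin{prop}\label{prop:typical}
There is $k_0$, depending only on $S$ and $\La$, with the following property.
Let $\mathcal P$ be the space of polynomials on $\BR^d$ of degree at most $k$,
where $k\ge k_0$, and let $N=\dim\mathcal P$. Then for every $f\in C^{1+\al}(M)$,
\[
\dim_H\{P\in\mathcal P: f+P\ \text{is not regular}\}\le N-1.
\]
\end{prop}

\begin{proof}
It suffices to consider $P$ in a fixed ball, so that the functions $f+P$ are
uniformly Lipschitz. We treat the two properties in turn.

\smallskip\noindent (R1) Choose an integer $B$ with $\la^B\le1/e$ and put
$C_0=1+3B\log\#\mathcal A$. Fix an integer $m\ge2C_0+2$ and put $k_0=m-1$. Let
$A$ be an integer with $(\#\mathcal A)^m\le e^A$ and $L^m\le e^{A/2}$.

Suppose that $m$ sequences violate (R1) for $f+P$ and some $n$. Replace their
common part outside $[-ABn,ABn]$ by a fixed continuation which depends only on
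the two end letters. The values of $(f+P)\circ\pi$ still lie in an interval of
length $O(e^{-An})$. The number of $m$-tuples obtainable in this way is at most
\[
(\#\mathcal A)^{mn+2ABn+1}\le e^{C_0An}=r^{-2C_0},\qquad r:=e^{-An/2}.
\]
Fix such a tuple and let $z_1,\dots,z_m$ be its image under $\pi$. By
Lemma~\ref{lem:sep} the polynomials
\[
Q_i(z)=\prod_{j\ne i}\frac{\langle z-z_j,z_i-z_j\rangle}{|z_i-z_j|^2}
\in\mathcal P
\]
have norm $O(L^{mn})=O(1/r)$. Also $Q_i(z_i)=1$ and $Q_i(z_j)=0$ for $j\ne i$.
Hence the equations $(f+P')(z_1)=\dots=(f+P')(z_m)$ define an affine subspace of
codimension $m-1$, and $P$ lies within $O(r)$ of it.

The polynomials which are bad for a given $n$ are thus covered by
$O(r^{-2C_0-(N-m+1)})=O(r^{-(N-1)})$ balls of radius $r$. Since $r$ decreases
geometrically with $n$, those which are bad for infinitely many $n$ form a set
of dimension at most $N-1$.

\medskip\noindent (R2) Fix $\e>0$ and a set $W\subset\La$ with
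$\ov{\dim}_BW<s$. Call $P$ {\em $r$-bad} if there are $z,z'\in W$ with
\[
|z-z'|\ge r^{1/\e},\qquad |(f+P)(z)-(f+P)(z')|\le r|z-z'|.
\]
If $P$ is $r$-bad for only finitely many $r=2^{-n}$, $n\ge1$, then $f+P$
satisfies the inequality of (R2) on $W$.

Take an $r^{1+1/\e}$-net in $W$ with $O(r^{-s(1+1/\e)})$ points. If $P$ is
$r$-bad and $r$ is small, then the second inequality holds, with $O(r)$ in place
of $r$, for two distinct points $z,z'$ of the net. The functional
$P\mapsto(P(z)-P(z'))/|z-z'|$ has norm bounded away from zero, since
$\mathcal P$ contains the linear functions. So each pair confines $P$ to a slab
of width $O(r)$. Consequently the inequality of (R2) fails on $W$ only for a set
of $P$ of dimension at most $N-1+2s(1+1/\e)$.

A subshift of zero entropy is contained in subshifts of finite type of
arbitrarily small entropy, and there are only countably many subshifts of finite
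type. By \eqref{eq:box}, the last bound therefore applies, for every $s>0$, to
the set of all $P$ for which (R2) fails with the given $\e$. It remains to let
$s\to0$ and take the union over rational $\e$.
\end{proof}

In the next section we deduce from (R1) that the entropy of $\J_t$ is
continuous. This makes (R2) available at the onset of chaos, where it forces the
survivors to touch the level set of $f$ at one point only. In
Section~\ref{sec:contact} we show that if this point is recurrent, then there
are cycles passing close to it which stay clear of the level set. In
Section~\ref{sec:main} we put these facts together.

\section{Continuity of entropy}

Put
\[
X_t=\{\om\in\Si: F(\si^j\om)\le t\ \text{for all}\ j\in\BZ\},\qquad
Z_t=\pi X_t.
\]
Thus $Z_t$ is the union of all full orbits avoiding $H_t$. It equals $\J_t$ in
the invertible case and $\bigcap_{n\ge0}S^n\J_t$ in the expanding case. The sets
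$X_t$, $Z_t$ and $\J_t$ have the same entropy, which we denote by $h(t)$; we put
$h(t)=0$ if they are empty.

The following lemma shows that most survivors approach the hole slowly.
Conditions of this kind appear as hypotheses in \cite{DWY,DW}.

\begin{lemma}\label{lem:slow}
Suppose that $f$ is regular and $h(t)>0$. Let $\mu$ be an ergodic measure of
maximal entropy for $X_t$. Then for $\mu$-almost every $\om$ there is $c>0$ such
that
\begin{equation}\label{eq:slow}
t-F(\si^j\om)\ge c\la^{|j|}\quad\text{for all}\ j\in\BZ.
\end{equation}
\end{lemma}

\begin{proof}
Write $h=h(t)$. We may assume that $A\ge\log(1/\la)$ in (R1). For large $|j|$
put $n=\lfloor|j|\log(1/\la)/(2A)\rfloor$, so that $n\le|j|/2$ and
$\la^{|j|}\le e^{-2An}$. Call a word indexed by $[-2|j|,2|j|]$ {\em $j$-bad} if
it extends to some $\om\in X_t$ with $t-F(\si^j\om)<\la^{|j|}$.

Suppose that $m$ distinct $j$-bad words agree outside $[j,j+n)$. Continue all of
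them in the same way to sequences in $\Si$. On these sequences $F\circ\si^j$ is
within $O(\la^{|j|})$ of $t$, which contradicts (R1). Thus the two parts of a
$j$-bad word outside $[j,j+n)$ determine it up to fewer than $m$ choices. Both
parts are words of $X_t$. So for any $\eta>0$ the number of $j$-bad words is
$O(e^{(h+\eta)(4|j|-n)})$.

The $j$-bad cylinders of measure at most $e^{-4(h-\eta)|j|}$ therefore have
total measure $O(e^{8\eta|j|-hn})$, which is summable over $j$ if $\eta$ is
small. By the Shannon--McMillan--Breiman theorem, the cylinder of almost every
$\om$ on $[-2|j|,2|j|]$ has measure at most $e^{-4(h-\eta)|j|}$ for all large
$|j|$. By the Borel--Cantelli lemma, almost every $\om$ satisfies
$t-F(\si^j\om)\ge\la^{|j|}$ for all but finitely many $j$. Poincar\'e recurrence
then gives $\mu\{F=t\}=0$, which takes care of the remaining $j$.
\end{proof}

\begin{thm}\label{thm:cont}
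If $f$ is regular, then $h$ is continuous on $\BR$.
\end{thm}

\begin{proof}
The function $h$ is nondecreasing. It is continuous from the right, because
$X_t=\bigcap_{t'>t}X_{t'}$ and entropy is continuous along decreasing sequences
of subshifts. For continuity from the left we may assume $h(t)>0$. We adapt
Katok's construction of horseshoes \cite{Ka}.

Let $\mu$ be as in Lemma~\ref{lem:slow}, and fix $c$ such that \eqref{eq:slow}
holds on a set of positive measure. Choose $R$ such that, for every $i\ge0$, the
values of $F$ on two sequences which agree on $[-R-i,R+i]$ differ by at most
$c\la^i/2$. Let $\eta>0$. We can find a set $G$ with $\mu(G)>0$, contained in one
cylinder on $[-R,R]$, and a number $n_0$, such that every $\om\in G$ satisfies
\eqref{eq:slow} and
\[
\mu[\om_0\dots\om_{n-1}]\le e^{-(h(t)-\eta)n},\qquad n\ge n_0.
\]
By ergodicity, $\mu(G\cap\si^{-n}G)\ge\mu(G)^2/2$ for infinitely many $n$. For a
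large $n$ of this kind, the sequences $\om\in G\cap\si^{-n}G$ supply at least
$e^{(h(t)-2\eta)n}$ different words $\om_0\dots\om_{n-1}$.

Let $\xi$ be any bi-infinite concatenation of these words with a block at
$[0,n)$, and let $\om\in G\cap\si^{-n}G$ supply that block. Then $\xi\in\Si$,
and $\xi$ agrees with $\om$ on $[-R,n+R]$. Let $0\le j<n$ and $i=\min\{j,n-j\}$.
Applying \eqref{eq:slow} to $\om$ or to $\si^n\om$, we get
\[
F(\si^j\xi)\le F(\si^j\om)+c\la^i/2\le t-c\la^i/2\le t-c\la^n/2.
\]
The same holds in every block, whence $h(t-c\la^n/2)\ge h(t)-2\eta$.
\end{proof}

\section{Holes with one contact point}\label{sec:contact}

The {\em height} of a cycle is the maximum of $f$ on it. Throughout this section
$f\in C^{1+\al}(M)$, the set $Z=SZ\subset\La$ is compact with $\ov{\dim}_BZ=0$,
and $x\in Z$. We assume that for every $\e>0$ there is $c_\e>0$ such that
\begin{equation}\label{eq:contact}
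f(z)\le f(x)-c_\e|z-x|^{1+\e}\quad\text{for all}\ z\in Z.
\end{equation}

\begin{Def}
We say that $x$ is {\em preceded by cycles} if every neighbourhood of $x$ meets
a cycle in $\La$ of height strictly less than $f(x)$.
\end{Def}

We shall produce such cycles by closing orbit segments whose ends are close to
$x$. The error in \eqref{eq:closing} is then as large as the room that
\eqref{eq:contact} leaves us, or larger, so we have to compute it to first order
and arrange for it to have the right sign.

For $y\in M$ write the orthogonal projection of $y-x$ to $T_xM$ as $y^s+y^u$,
with $y^s\in E^s_x$ and $y^u\in E^u_x$. Let $\phi_j=D_x(f\circ S^j)$; its norm
is $O(L^{|j|})$. For small $\de>0$ put
\[
\ell=\log(1/\de),\qquad T=\lfloor\al\ell/(2\log L)\rfloor.
\]
All estimates below refer to $\de\to0$, and $c$ stands for positive constants
independent of $\de$. By Taylor's formula, if $|y-x|=O(\de)$ and $|j|\le T$, then
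\begin{align}
S^jy-S^jx&=D_xS^j(y^s+y^u)+O(\de^{1+\al/2}),\label{eq:linS}\\
f(S^jy)-f(S^jx)&=\phi_j(y^s)+\phi_j(y^u)+O(\de^{1+\al/2}).\label{eq:linf}
\end{align}

\begin{lemma}\label{lem:first}
{\rm(i)} Suppose that $y$ and $z$ are within $O(\de)$ of $x$, that $0\le j\le T$
and that $|S^jy-S^jz|=O(\de)$. Then
\[
|D_xS^i(y^u-z^u)|=O(\la^{j-i}\de),\qquad 0\le i\le j.
\]
In the invertible case the same holds for $S^{-1}$ and the stable components.

{\rm(ii)} For $\theta>0$ put
$\be=\log(1/\la)\cdot\min\{\theta,\al/(2\log L)\}\le\al/2$. Suppose that $z$ and
$z'=S^nz$ lie in $B(x,2\de)$ and $n\ge\theta\ell$. If $p$ closes this segment,
then
\[
p^u=z^u+O(\de^{1+\be}),\qquad p^s=(z')^s+O(\de^{1+\be}).
\]
\end{lemma}

\begin{proof}
(i) By \eqref{eq:linS} and the contraction on $E^s$, the vector
$D_xS^j(y^u-z^u)$ is $O(\de)$. Now use the expansion on $E^u$.

(ii) Let $j=\min\{T,\lfloor\theta\ell\rfloor\}$. By \eqref{eq:closing} we may
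apply (i) with $i=0$ to $p$ and $z$. In the invertible case we also apply it to
$p$ and $z'$ with $S^{-1}$.
\end{proof}

Recall that $x$ is {\em recurrent} if it belongs to its own $\om$-limit set. To
use Lemma~\ref{lem:first} for such a point we need scales which its orbit
actually visits and at which there are no quick returns.

\begin{lemma}\label{lem:scale}
Let $x$ be recurrent and not periodic. There are $\theta>0$ and arbitrarily
small numbers of the form $\de=|S^kx-x|$, $k\ge1$, such that
\begin{equation}\label{eq:return}
y,S^jy\in B(x,\sqrt\de),\ \ j\ge1\quad\Longrightarrow\quad j\ge\theta\ell.
\end{equation}
\end{lemma}

\begin{proof}
Put $d_n=|S^nx-x|$, $\tau(s)=\min\{n\ge1:d_n\le e^{-s}\}$ and
$\theta_0=1/(10\log L)$. We show first, in the manner of the Fine--Wilf theorem,
that $\tau(s)\ge\theta_0s$ for arbitrarily large $s$.

Assume the contrary. For a large integer $s$ let $p_s$ close the segment
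$x,\dots,S^{\tau(s)}x$. Write $p=p_s$, $p'=p_{s+1}$, $n=\tau(s)$ and
$n'=\tau(s+1)$. Up to time $n+n'$ the orbits of $p$ and $p'$ are within
$O(L^{n+n'}e^{-s})=o(1)$ of each other. As $S^{n'}p'=p'$, we get
$|S^{i+n'}p-S^ip|=o(1)$ for $0\le i\le n$, and hence for all $i$. By
expansiveness $S^{n'}p=p$, and by expansiveness again $p=p'$. Since $p_s\to x$,
the point $x$ is periodic, a contradiction.

Now fix a large $s$ with $\tau(s)\ge\theta_0s$. Among the numbers
$d_k\le e^{-4s}$, $k\ge1$, choose one, $\de$, which is at least half of their
supremum. Thus $\ell\ge4s$ and
\begin{equation}\label{eq:gap}
d_i\le e^{-4s}\quad\Longrightarrow\quad d_i\le2\de.
\end{equation}
Put $\theta=\theta_0/16$ and $n=\tau(\ell/4)$. We claim that $n\ge\theta\ell$.
If $\ell\le16s$, this follows from $n\ge\tau(s)$. Suppose that $\ell>16s$ and
$n<\theta\ell$. Then $d_n\le2\de$ by \eqref{eq:gap}. If $d_{in}\le2\de$, then
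\[
d_{(i+1)n}\le L^nd_{in}+d_n\le4L^n\de\le\de^{1/4}\le e^{-4s},
\]
so $d_{(i+1)n}\le2\de$ as well. Hence $|S^{j+n}x-S^jx|\le4L^n\de<\rho_0$ for all
$j\ge0$. By expansiveness, $S^n$ fixes every point of the $\om$-limit set of
$x$, including $x$. This contradiction proves the claim.

Finally, if $y,S^jy\in B(x,\sqrt\de)$ with $1\le j<\theta\ell$, then
$d_j\le(L^j+1)\sqrt\de\le e^{-\ell/4}$, which is impossible by the claim.
\end{proof}

\begin{prop}\label{prop:recurrent}
If $x$ is recurrent and not periodic, then it is preceded by cycles.
\end{prop}

\begin{proof}
Take $\theta$ and a small $\de=|S^kx-x|$ from Lemma~\ref{lem:scale}. Take $\be$
from Lemma~\ref{lem:first} and put $\e=\be/4$. Let $z_0=S^kx$, and let
$z_1,z_2,\dots$ be the subsequent visits of the orbit of $z_0$ to $B(x,2\de)$.
Put
\[
a_i=\phi_0(z_i^s),\qquad b_i=-\phi_0(z_i^u).
\]
By \eqref{eq:contact} and \eqref{eq:linf},
\begin{equation}\label{eq:ab}
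b_0-a_0\ge c\de^{1+\e},\qquad b_i-a_i\ge-O(\de^{1+\al/2})\quad(i\ge1).
\end{equation}
So the sequence $a_0,b_0,a_1,b_1,\dots$ begins by going up, and it hardly goes
down from any $a_i$ to $b_i$. We shall find a definite step down from some
$b_{i-1}$ to $a_i$.

Since $\ov{\dim}_BZ=0$, all the $a_i$ and $b_i$ are covered by $\de^{-o(1)}$
intervals of length $\de^2$. Hence $(a_0,b_0)$ contains an interval $(w-g,w+g)$,
with $g=\de^{1+2\e}$, which is free of them. By \eqref{eq:ab}, if $a_i>w$, then
$b_i>w$. The point $z_0$ is recurrent, so there is a least $i\ge1$ with $a_i<w$.
For this $i$ we have $b_{i-1}>w$, and therefore $a_i-b_{i-1}\le-2g$.

Let $p$ close the segment from $z_{i-1}$ to $z_i=S^nz_{i-1}$. By
\eqref{eq:return} we have $n\ge\theta\ell$, so Lemma~\ref{lem:first}(ii) yields
\[
f(p)-f(x)=a_i-b_{i-1}+O(\de^{1+\be})<0.
\]
Now let $0<j<n$ and $y=S^jz_{i-1}$, so that $y\in Z$ and $|y-x|>2\de$. If
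$|y-x|>\sqrt\de$, then $f(y)\le f(x)-c\de^{(1+\e)/2}$, while $|S^jp-y|=O(\de)$.
Otherwise $\min\{j,n-j\}\ge\theta\ell$ by \eqref{eq:return}, and so
$|S^jp-y|=O(\de^{1+\be})$, while $f(y)\le f(x)-c\de^{1+\e}$. In both cases
$f(S^jp)<f(x)$. As $|p-x|=O(\de)$, we are done.
\end{proof}

If $x$ is periodic, then \eqref{eq:return} fails at all small scales. Here we
follow an idea from \cite{Mo}: an orbit gains by spending less time near the
cycle of $x$.

\begin{prop}\label{prop:periodic}
Let $x$ be periodic. Suppose that for every $\eta>0$ there is a cycle in $\La$,
other than that of $x$, which meets $B(x,\eta)$ and lies in the
$\eta$-neighbourhood of $Z$. Then $x$ is preceded by cycles.
\end{prop}

\begin{proof}
Let $q$ be the least period of $x$. Put $\theta=\al/(8\log L)$ and take $\be$
from Lemma~\ref{lem:first}. Fix an integer $K_0\ge2$ with $\la^{K_0}\le L^{-3}$.
For small $\de$ put
\[
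k=q\lceil\ga\ell\rceil,\qquad K=K_0k,\qquad \rho=\la^k\de,
\]
where the constant $\ga>0$ is so small that $L^K\le\de^{-\be/4}$. Then
$2k\le K\le\theta\ell$, and both $L^K\de^{1+\be}$ and $\de^{1+\al/2}$ are at
most $\rho$. Fix $\e\in(0,1/2)$ so small that
\begin{equation}\label{eq:eps}
\rho=o(\de^{1+\e}),\qquad \de L^{-3k}+\de^2=o\big((\de L^{-2k})^{1+\e}\big).
\end{equation}
Let $(y_i)_{i\in\BZ}$ be the cycle given by the hypothesis for $\eta=\de^2$. By
\eqref{eq:contact},
\begin{equation}\label{eq:contact2}
f(y_i)\le f(x)-c|y_i-x|^{1+\e}+O(\de^2).
\end{equation}

A {\em run} is a maximal progression of times $i,i+q,\dots,i'$ at which this
cycle is in $B(x,\de)$. It is {\em long} if $i'-i\ge2k$. Runs are finite by
expansiveness. They do not interlace, since at the times in between the cycle is
near other points of the orbit of $x$. Long runs exist, because the cycle meets
$B(x,\de^2)$. Let $z$ be the last point of a long run and $z'=S^nz$ the first
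point of the next long run. Let $p$ close this segment. We claim that the cycle
of $p$ has height less than $f(x)$, which will prove the proposition.

Lemma~\ref{lem:first}(i), with $x$ as one of the two points, gives
\begin{equation}\label{eq:pure}
|z^s|=O(\rho),\qquad |D_xS^j(z')^u|=O(\rho)\quad(0\le j\le k).
\end{equation}
Since $S^qz\notin B(x,\de)$, we have $|z-x|\ge\de L^{-q}$, whence
$|z^u|\ge c\de$. By \eqref{eq:linS},
\begin{equation}\label{eq:leave}
c\la^{-j}\de\le|S^jz-S^jx|=o(1),\qquad 0\le j\le T.
\end{equation}
Hence $S^jz\notin B(x,\de)$ for $2k\le j\le T$. As $S^{n+2k}z\in B(x,\de)$, we
get $n>T-2k$. In particular $n>2K$ and $n\ge\theta\ell$, so
Lemma~\ref{lem:first}(ii) applies. We now have three ranges of times.

\smallskip\noindent (a) Let $0\le j\le K$. If $q$ does not divide $j$, then
$S^jp$ is within $o(1)$ of $S^jx\ne x$, so $f(S^jp)<f(x)$. If $q$ divides $j$,
then \eqref{eq:linf} and Lemma~\ref{lem:first}(ii) give
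\[
f(S^jp)-f(x)=\phi_j(z^u)+\phi_j((z')^s)+O(\rho).
\]
By \eqref{eq:linf} and \eqref{eq:eps}--\eqref{eq:leave},
\[
\phi_j(z^u)=f(S^jz)-f(x)+O(\rho)\le-c\de^{1+\e}.
\]
If $j\le k$, then similarly $\phi_j((z')^s)=f(S^jz')-f(x)+O(\rho)\le O(\rho)$.
If $j>k$, then $\phi_j((z')^s)=O(\rho)$ by the contraction on $E^s$. In either
case $f(S^jp)<f(x)$.

\smallskip\noindent (b) Let $K<j<n-K$. The point $S^jz$ is not in a long run, so
$S^{j+i}z\notin B(x,\de)$ for some multiple $i$ of $q$ in $[0,2k]$. Hence
$|S^jz-x|\ge\de L^{-2k}$. On the other hand,
$|S^jp-S^jz|=O(\de\la^K)=O(\de L^{-3k})$. Now \eqref{eq:eps} and
\eqref{eq:contact2} give $f(S^jp)<f(x)$.

\smallskip\noindent (c) Let $n-K\le j<n$. In the invertible case this is (a) for
$S^{-1}$, with the roles of $z$ and $z'$ exchanged. In the expanding case
\eqref{eq:pure} gives $|z'-x|=O(\rho)$. Suppose that $|S^jz-x|\le\sqrt\de$. Then
the orbit of $S^jz$ stays within $L^K\sqrt\de=o(1)$ of that of $x$ until it
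reaches $z'$. So $q$ divides $n-j$, and $S^{n-q}z$ is within $o(1)$ of $x$. Since
$S^q$ is a diffeomorphism near $x$, we get $|S^{n-q}z-x|=O(\rho)<\de$. This is
impossible, because $z'$ begins a run. Thus $|S^jz-x|>\sqrt\de$, and
$f(S^jp)<f(x)$ follows from \eqref{eq:closing} and \eqref{eq:contact2}.
\end{proof}

\section{A description of the typical route to chaos}\label{sec:main}

Put
\[
t_*=\sup\{t:h(t)=0\}.
\]
This number is finite, since $\La$ has positive entropy. The following lemma
uses only the continuity of $f$.

\begin{lemma}\label{lem:soft}
{\rm(i)} If $\limsup_{j\to+\infty}F(\si^j\om)<t_*$, then $\om$ is eventually
periodic to the right. The same holds to the left.

{\rm(ii)} The number of cycles of height at most $t$ is finite for $t<t_*$ and
infinite for $t>t_*$.
\end{lemma}

\begin{proof}
Let $t<t'$. Consider the finite graph whose edges are the words
$\om_{-R}\dots\om_R$ with $F(\om)\le t$, each leading from its prefix to its
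suffix of length $2R$. Its bi-infinite paths form a subshift of finite type $Y$,
and $X_t\subset Y\subset X_{t'}$ if $R$ is large. If $t'<t_*$, then $h(Y)=0$. So
the simple loops of the graph are disjoint, and every one-sided infinite path
ends up in one of them. If $t>t_*$, then $h(Y)>0$, so $X_{t'}$ contains
infinitely many periodic sequences. Both claims follow.
\end{proof}

We are ready to prove the main result. Recall that by
Proposition~\ref{prop:typical} it applies to $f+P$ for every $f\in C^{1+\al}(M)$
and all $P\in\mathcal P$ outside a set of codimension at least one.

\begin{thm}\label{thm:main}
Let $f$ be regular. Then the entropy of $\J_t$ is continuous in $t$, and the
following hold.
\begin{enumerate}
\item[(i)] The set $\J_t$ is at most countable for $t<t_*$. It has positive
entropy and positive Hausdorff dimension for $t>t_*$.
\item[(ii)] The cycles of height less than $t_*$ form a nonempty, finite or
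infinite, sequence $\Ga_1,\Ga_2,\dots$ with heights $t_1<t_2<\cdots$. We have
$\J_t=\varnothing$ for $t<t_1$, and $Z_t=\Ga_1$ for $t_1\le t<t_2$. (If $\Ga_1$
is the only such cycle, read $t_*$ for $t_2$.)
\item[(iii)] There is exactly one point $x\in Z_{t_*}$ with $f(x)=t_*$, and one
of two alternatives takes place:
\begin{itemize}
\item the sequence $(\Ga_n)$ is infinite, and $t_n\to t_*$;
\item the sequence $(\Ga_n)$ is finite, $x$ is not periodic, and the forward
orbit of $x$ tends to one of the $\Ga_n$. In the invertible case its backward
orbit also tends to one of the $\Ga_n$.
\end{itemize}
\end{enumerate}
\end{thm}

\begin{proof}
Continuity is Theorem~\ref{thm:cont}. Countability follows from
Lemma~\ref{lem:soft}(i), and positivity of the dimension from the inequality
$h(t)\le\log L\cdot\dim_H\J_t$, valid for any $L$-Lipschitz map of a compact set
\cite{Mi}. This proves (i).

By continuity, $h(t_*)=0$. Hence $Z:=Z_{t_*}$ has zero box dimension by
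\eqref{eq:box}, and (R2) applies to it. In particular $f$ is injective on $Z$,
so different cycles of height at most $t_*$ have different heights. By
Lemma~\ref{lem:soft}(ii), those of height less than $t_*$ can be listed in
increasing order of height, and $t_n\to t_*$ if the list is infinite. So far the
list might be empty.

If the list is infinite, then the highest points of the $\Ga_n$ accumulate at a
point $x\in Z$ with $f(x)=t_*$, and the first alternative in (iii) holds.

Suppose that it is finite or empty. By Lemma~\ref{lem:soft}(ii) there is a
sequence of cycles whose heights decrease strictly to $t_*$. Since
$Z=\bigcap_{t>t_*}Z_t$, these cycles eventually lie in any neighbourhood of $Z$.
Their highest points converge to the unique $x\in Z$ with $f(x)=t_*$. By (R2),
the pair $Z,x$ satisfies \eqref{eq:contact}.

The point $x$ is not preceded by cycles, because only finitely many cycles have
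height less than $t_*$, and none contains $x$. By
Proposition~\ref{prop:periodic} it is not periodic, and then by
Proposition~\ref{prop:recurrent} it is not recurrent. So its $\om$-limit set is a
compact subset of $Z\setminus\{x\}$, on which $f<t_*$. By
Lemma~\ref{lem:soft}(i), the forward orbit of $x$ tends to a cycle of height less
than $t_*$. In the invertible case the same argument applies to $S^{-1}$. This
proves (iii) and shows that the list is not empty.

It remains to describe $Z_t$ for $t<t_2$. By Lemma~\ref{lem:soft}(i), every full
orbit in $Z_t$ tends in both directions to cycles of height at most $t$. Hence
$Z_t$ and $\J_t$ are empty for $t<t_1$. For $t_1\le t<t_2$ both limits are
$\Ga_1$. If the orbit were not $\Ga_1$ itself, shadowing would give $h(t')>0$ for
all $t'>t$, which contradicts $t<t_*$.
\end{proof}

As a first corollary, the only supercritical holes which can occur in a typical
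family are the analogues of the degenerate holes $(a,1/2)$.

\begin{cor}
Let $f$ be regular and let $H_t$ be supercritical. Then $t=t_*$, and the only
point of $Z_t$ at which $f=t$ is a nonperiodic point whose orbit tends to a fixed
point outside $\ov{H_t}$. In particular, no hole $H_t$ whose closure contains all
the fixed points of $S$ in $\La$ is supercritical.
\end{cor}

\begin{proof}
We have $\ov{H_{t''}}\subset H_t$ and $\ov{H_t}\subset H_{t'}$ whenever
$t'<t<t''$. So $t=t_*$, and all the $\Ga_n$ are fixed points. There are finitely
many fixed points, whence the second alternative in (iii) holds.
\end{proof}

In the invertible case the {\em Markov} and {\em Lagrange spectra} of $f$ are
\[
\Big\{\sup_{n\in\BZ}f(S^ny):y\in\La\Big\}\quad\text{and}\quad
\Big\{\limsup_{n\to+\infty}f(S^ny):y\in\La\Big\}.
\]
If $f$ is regular, then by Lemma~\ref{lem:soft}(i) the part of the Lagrange
spectrum below $t_*$ consists of the heights of the $\Ga_n$. It is thus discrete
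and nonempty, like the classical spectrum below $3$. Our second corollary answers
the question of Yoccoz.

\begin{cor}
Let $\mathcal U$ be the set of continuous functions $f$ such that, for some $t$,
the set $Z_t$ is a single cycle of height less than $t$. Then $\mathcal U$ is
$C^0$-open. It is dense in $C^r(M)$ for $0\le r\le\infty$, and prevalent in the
sense of \cite{HSY} for $1<r\le\infty$. In the invertible case the Markov and
Lagrange spectra of any $f\in\mathcal U$ have the same minimum, which is the
height of a cycle and is isolated in both.
\end{cor}

\begin{proof}
Suppose that $Z_t$ is a cycle of height less than $t-2\eta$ for $f$, and
$\|g-f\|_\infty<\eta$. Then for $g$ this cycle has height less than $t-\eta$ and
is the whole of $Z_{t-\eta}$. So $\mathcal U$ is open. By
Theorem~\ref{thm:main}(ii) it contains all regular functions. Hence
Proposition~\ref{prop:typical} gives prevalence and, as smooth functions are
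dense in $C^r$ for $r\le1$, density.\footnote{Here $r=0$, $r=1$ or $r>1$.} The
last claim follows from the definition of $\mathcal U$, since an orbit along
which $\limsup f\le t$ has its $\om$-limit set in $Z_t$.
\end{proof}

\begin{example}
Each alternative in Theorem~\ref{thm:main}(iii) holds on an open set of
functions for a suitable map. Let $\La$ be the middle-third Cantor set and let
$f'>0$ on $[0,1]$, so that the holes are the sets $\La\cap(a,1]$. If $Sx=3x$ on
the left third and $Sx=3x-2$ on the right third, then $0$ is the only survivor
for $0\le a<2/3$, while the entropy is positive for $a>2/3$. This is the second
alternative, with $x=2/3$. If the right branch is $3-3x$ instead, we get the
period-doubling cascade of kneading theory \cite{MT}, which is the first
alternative.
\end{example}

\begin{example}\label{ex:sharp}
The exceptional set cannot be made smaller in dimension. Let $(a,b)$ be a
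Sturmian hole for the doubling map of the circle. By \cite{Si} it is
supercritical, and its survivor set contains a minimal Cantor set to which $a$
and $b$ belong. Choose a smooth $f$ which is positive on $(a,b)$, negative
outside $[a,b]$, and has simple zeros at $a$ and $b$. For every small
$P\in\mathcal P$ with $P(a)=P(b)$ we have $\{f+P>P(a)\}=(a,b)$. So
Theorem~\ref{thm:main}(iii) fails for $f+P$ on an open piece of a hyperplane.
\end{example}

\begin{rmk}
We have not described the combinatorics of the infinite cascades. It would be
interesting to know which of them, besides period doubling, persist under
perturbation of $f$ in higher dimensions. Nor does
Proposition~\ref{prop:typical} decide whether a particular function is regular,
for instance the square of the distance to a given point.
\end{rmk}

\end{document}
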